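\documentclass[12pt,letterpaper,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Ooguri-Vafa-like smoothing for hyperk\"ahler geometries associated to BPS structures with wall-crossing}
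\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for large $R$, the instanton corrected hyperk\"ahler (HK) metric of Gaiotto, Moore and Neitzke extends smoothly over the nodal fibers, as conjectured by Neitzke. The base may have any dimension, and the BPS spectrum may be infinite and mutually non-local, provided that it satisfies the support property, an exponential bound and the wall-crossing formula. The extended metric is positive definite and exponentially close to an Ooguri-Vafa-like model. We also treat normal crossings of the discriminant, and non-primitive vanishing charges, where the predicted orbifold singularities appear. For the HK geometry associated to the resolved conifold by Alim, Saha and Tulli, we determine exactly for which $R$ the metric extends over the whole singular fiber.
\end{abstract}

\tableofcontents

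\section{Introduction}

An affine special K\"ahler (ASK) manifold $B'$ with a charge lattice determines a torus bundle over $B'$ carrying a semi-flat hyperk\"ahler (HK) metric. In the examples coming from $N=2$ theories, $B'$ is the complement of a discriminant divisor $D$ in a complex manifold $B$. The tori degenerate over $D$, and the semi-flat metric is singular there. Gaiotto, Moore and Neitzke (GMN) \cite{GMN} proposed to correct this metric using the BPS indices $\Omega(\gamma)$. The corrected metric is described by twistor coordinates that solve a system of integral equations depending on a parameter $R>0$. Its continuity rests on the wall-crossing formula of Kontsevich and Soibelman \cite{KS08}.\\

The corrections are meant to repair the metric at $D$. Neitzke formulated this as follows \cite[Section 7]{Ne}. Suppose that along a component of $D$ the central charge of a primitive charge $\gamma_0$ vanishes, that $\Omega(\gamma_0)=1$, and that the monodromy is of Picard-Lefschetz type. Then, in the presence of the rest of the spectrum, the corrected metric should for large $R$ resemble the Ooguri-Vafa metric and extend smoothly over that component. If $\gamma_0$ is $d$ times a primitive charge, the extension should instead have $d$ singularities of type $A_{d-1}$. The closest results known to us are the following.

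\begin{itemize}
\item If $\pm\gamma_0$ are the only BPS charges and $\dim B=1$, one obtains the Ooguri-Vafa metric \cite{OV,GW,GMN} and its variants on focus-focus fibrations \cite{Zh}.
\item Alim, Saha and Tulli \cite[Section 3.3]{AST} treated the infinite, mutually local spectrum of the resolved conifold. They showed that the K\"ahler forms differ from those of the Ooguri-Vafa space by smooth forms. The HK structure therefore extends over those points of the singular fiber where the forms are non-degenerate. These points were not determined.
\item Garza \cite{Ga} studied the integral equations for $\dim B=1$. His extension theorem concerns the pentagon example, which has at most six BPS charges.
\item Fredrickson and Zimet \cite{FZ} constructed smooth model geometries in all dimensions from the charges whose central charge becomes small at $D$. They propose to include the remaining charges by an iteration starting at these models, and defer this to later papers.
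\end{itemize}

In this work we prove both of Neitzke's assertions, in any dimension and without assuming that the spectrum is finite or mutually local. In particular, BPS rays and walls may be dense.\\

We call the charges whose central charge vanishes on $D$ light, and the other BPS charges heavy. The difficulty is that the twistor coordinate of a single heavy charge can blow up at the node of the singular fiber, so it is not a small perturbation there. We use the wall-crossing formula to assemble all heavy charges into finitely many Hamiltonians, and show that these are holomorphic and exponentially small on the whole model space. Their flows act on the complexification of the model. We then solve a Riemann-Hilbert problem with values in that complexification, in which the singular fibers play no special role.\\

Several ingredients come from earlier work. Perturbing around the light model is the strategy proposed in \cite{Ne,FZ}, and collecting BPS rays into finitely many jumps appears in \cite{Ga}. Deforming a twistor space by symplectic gluing maps goes back to \cite{Pe,HKLR}. The convergence of wall-crossing products under exponential bounds is studied in \cite{Br,KS20}. The algebraic reason why our Hamiltonians are regular is familiar from focus-focus singularities \cite{KS06} and upper cluster algebras \cite{BFZ}.\\

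\textbf{Outline of the paper and statement of main results:}\\

In Section \ref{secBPS} we review the GMN construction and state our hypotheses. These are collected in the notion of a variation of BPS structures that is nodal of type $(d_1,\dots,d_k)$ at a point (Definition \ref{nodal}). Here $k$ is the number of branches of $D$ through the point, and $d_j$ is the divisibility of the light charge $\gamma_j$. Neitzke's conjecture is the case $k=1$. In Section \ref{secmodel} we describe the completion $\cM$ of the torus bundle and its model HK structure $(\omega^0_1,\omega^0_2,\omega^0_3)$. In Section \ref{secheavy} we construct the Hamiltonians, and in Section \ref{secsmooth} we prove the main result.\\

\textbf{Theorem} \ref{main}: Consider a variation of BPS structures that is nodal at $u_0$. There are a neighborhood of $u_0$ and constants $c,\kappa>0$ such that, for all sufficiently large $R$, the space $\cM$ carries over this neighborhood a positive definite HK structure
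\begin{equation}
\omega_1=\omega_1^0,\qquad \omega_2=\omega_2^0,\qquad \omega_3=\omega_3^0+\eta,\qquad |\nabla^l\eta|\le C_le^{-cR}\quad(l\geq 0).
\end{equation}
The estimate holds everywhere, including the singular fibers. Where all $|Z_{\gamma_j}|>e^{-\kappa R}$, the GMN equations have a unique small solution, and the HK structure that it defines is identified with the one above by a fiber-preserving diffeomorphism. The space $\cM$ is a manifold if all $d_j=1$. For $k=1$ it has $d_1$ singular loci of transverse type $A_{d_1-1}$.\\

In Section \ref{seccon} we return to the resolved conifold and settle the non-degeneracy question left open in \cite{AST}. The answer shows that the restriction to large $R$ in Theorem \ref{main} is necessary.\\

\textbf{Theorem} \ref{conifold}: There is an explicit constant $R_c$, with $1.76<R_c<1.77$, such that the K\"ahler forms associated to the resolved conifold (with $\theta_f=0$) are non-degenerate along the whole singular fiber if and only if $R>R_c$. In that case they define a smooth positive definite HK metric near this fiber. For $R<R_c$, and in particular for the value $R=1$ used in \cite{AST}, they degenerate on exactly two circles of the fiber.

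\section{Variations of BPS structures near the discriminant}\label{secBPS}

\subsection{Review of the GMN equations and the wall-crossing formula}

We follow the conventions of \cite[Sections 2.2 and 3.1]{AST}, with $Z$ replaced by $RZ$. We consider tuples $(B',\Gamma,Z,\Omega)$, where:
\begin{itemize}
\item $B'$ is a complex manifold of dimension $r$.
\item $0\to\Gamma_f\to\Gamma\to\Gamma_g\to0$ is an extension of local systems of lattices with $\Gamma_f$ trivial. It carries a skew pairing with radical $\Gamma_f$. Locally there are sections $(m_i,e^i)_{i=1}^r$ projecting to a Darboux frame of $\Gamma_g$, with $\langle m_i,e^j\rangle=\delta_i^j$.
\item $Z$ is a holomorphic section of $\Gamma^*\otimes\C$, constant on $\Gamma_f$, which defines a positive definite ASK geometry.
\item $\Omega(\gamma;u)=\Omega(-\gamma;u)$ are integers, with $\Omega(0;u)=0$. We call $\gamma$ active at $u$ if $\Omega(\gamma;u)\ne0$.
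\end{itemize}

We write $\ell_\gamma(u)=\R_-Z_\gamma(u)$. The \emph{wall of $\gamma$} is the set of $(u,\vt)\in B'\times\R$ with $\ell_\gamma(u)=e^{i\vt}\R_+$. A point $u$ is \emph{generic} if each function $\im(Z_\gamma\overline Z_{\gamma'})$ is either non-zero at $u$ or identically zero near $u$. The other points form a countable union of proper real analytic subsets. At a generic point, charges with the same ray have proportional $\dd Z_\gamma$. Their images in $\Gamma_g\otimes\R$ are then proportional, so their pairing is zero. A pair $\xi=(u,\vt)$ is generic if $u$ is generic and $\xi$ lies on no wall.\\

Let $\mathbb T_u$ be the twisted torus, with functions $X_\gamma$ satisfying $X_\gamma X_{\gamma'}=(-1)^{\langle\gamma,\gamma'\rangle}X_{\gamma+\gamma'}$. The leaves on which the $X_\gamma$ with $\gamma\in\Gamma_f$ are constant carry the symplectic form
\begin{equation}
\sigma=\frac1{4\pi^2}\sum_i\dd\log X_{m_i}\wedge\dd\log X_{e^i}.
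\end{equation}
The Hamiltonian vector field $V_H$ of a function $H$ is defined by $\iota_{V_H}\sigma=\dd H$ along the leaves. The form $\sigma$ is preserved by the birational maps $\cK_\gamma$ given by
\begin{equation}
\cK_\gamma^*X_\mu=X_\mu(1-X_\gamma)^{\langle\gamma,\mu\rangle}.
\end{equation}

Fix a homomorphism $\theta_f:\Gamma_f\to\R/2\pi\Z$. Let $\cM'\to B'$ be the bundle of maps $\theta:\Gamma_u\to\R/2\pi\Z$ that extend $\theta_f$ and satisfy $\theta_{\gamma+\gamma'}=\theta_\gamma+\theta_{\gamma'}+\pi\langle\gamma,\gamma'\rangle$. At a point of $\cM'$ over a generic $u$, the GMN equations are
\begin{equation}\label{GMN}
\begin{gathered}
\cX_\gamma=\cX^{\rm sf}_\gamma e^{\Upsilon_\gamma},\qquad \cX^{\rm sf}_\gamma(\zeta)=\exp\big(\pi RZ_\gamma/\zeta+i\theta_\gamma+\pi R\zeta\overline Z_\gamma\big),\\
\Upsilon_\gamma(\zeta)=-\frac1{4\pi i}\sum_{\gamma'}\Omega(\gamma';u)\langle\gamma,\gamma'\rangle\int_{\ell_{\gamma'}}\frac{\dd\zeta'}{\zeta'}\frac{\zeta'+\zeta}{\zeta'-\zeta}\log\big(1-\cX_{\gamma'}(\zeta')\big).
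\end{gathered}
\end{equation}
Here $\cX_\gamma$ is defined off the rays that contribute to $\Upsilon_\gamma$. When $\zeta$ crosses $\ell_\gamma$ counterclockwise, $\cX$ jumps by $\cK_\gamma^{\Omega(\gamma)}$. The K\"ahler forms are to be read off from
\begin{equation}\label{varpi}
\varpi(\zeta)=\cX(\zeta)^*\sigma=-\frac i{2\zeta}\omega_++\omega_3-\frac{i\zeta}2\overline\omega_+,\qquad\omega_+=\omega_1+i\omega_2.
\end{equation}
They differ from those of \cite{GMN,Ne} by an overall factor $R$.\\

We use the wall-crossing formula in its path-ordered form \cite{KS13}, which is suited to dense rays. Let $O\subset B'\times\R$ be open and simply connected. A charge is \emph{relevant} for $O$ if it is active at some point of its wall in $O$. Suppose that the relevant charges lie in a closed strictly convex cone. A path in $O$ with generic endpoints is \emph{admissible} if it meets the wall of each relevant charge finitely many times, transversally, and over generic points. To such a path we attach the composition, in the order of crossing, of the maps $\cK_\gamma^{\pm\Omega(\gamma;u)}$. The sign is $+$ when $e^{i\vt}$ passes $\ell_\gamma$ counterclockwise. This is a formal automorphism, given by series in the $X_\gamma$ with $\gamma$ in the cone.

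\begin{dfn}\label{WCF}
$\Omega$ satisfies the wall-crossing formula if, for every such $O$, this automorphism depends only on the initial point $\xi$ and the final point $\xi'$. We denote it by $T(\xi',\xi)$.
\end{dfn}

For a path with $u$ fixed, $T$ is the Kontsevich-Soibelman product over a sector. For rectangles, Definition \ref{WCF} is the usual statement that this product changes only when rays enter or leave the sector.

\subsection{Nodal points of the discriminant}

Let $B$ be a polydisc with center $u_0$ and coordinates $a^1,\dots,a^r$. Let $0\le k\le r$, assume that $a^j(u_0)=0$ for $j\le k$, and put $D=\{a^1\cdots a^k=0\}$ and $B'=B\setminus D$. The index $j$ will always run from $1$ to $k$.

\begin{dfn}\label{nodal}
The tuple $(B',\Gamma,Z,\Omega)$ is \emph{nodal at $u_0$}, of type $(d_1,\dots,d_k)\in\Z_{>0}^k$, if the following holds.
\begin{itemize}
\item[(N1)] There is a multivalued frame $(m_i,e^i)$ as above such that, with $\gamma_j:=d_je^j$, the monodromy around $a^j=0$ is $\gamma\mapsto\gamma+\langle\gamma,\gamma_j\rangle\gamma_j$. With $z_j:=d_ja^j=Z_{\gamma_j}$, we have
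\begin{equation}
Z_{e^i}=a^i,\qquad Z_{m_i}=\frac{\partial}{\partial a^i}\Big(F+\frac1{4\pi i}\sum_jz_j^2\big(\log z_j-\tfrac32\big)\Big).
\end{equation}
Here $F$ is holomorphic on $B$, and $(\im\partial_i\partial_{i'}F(u_0))_{i,i'>k}$ is positive definite.
\item[(N2)] $\Omega(\pm\gamma_j;u)=1$ for all $u$. There are $c_0,c_1>0$ such that every other charge $\gamma$ active at some $u\in B'$ satisfies
\begin{equation}
|Z_\gamma(u)|\ge c_0\|\gamma\|,\qquad|\Omega(\gamma;u)|\le e^{c_1\|\gamma\|}.
\end{equation}
\item[(N3)] $\Omega$ satisfies the wall-crossing formula.
\end{itemize}
In (N2), a branch of the frame with $|\arg z_j|\le\pi$ identifies $\Gamma_u$ with a fixed lattice $\Lambda$, and $\|\cdot\|$ is a norm with $\|\gamma\|\ge1$ on $\Lambda\setminus\{0\}$.
\end{dfn}

Condition (N1) is the standard form of the periods near nodal fibers. Condition (N2) is the support property together with a precise form of the growth condition \cite[Condition 6]{Ne}. Passing to any other bounded range of $\arg z_j$ only changes $c_0$ and $c_1$. Only a bounded range will occur, and we choose the constants to work for all of it.\\

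We write $B_\delta$ for the polydisc of radius $\delta$ around $u_0$, and $\zeta=e^{s+i\vt}$. We first choose $\delta$ small, then $\kappa>0$ small, and finally $R$ large. The letters $c,C$ denote positive constants that may change from line to line. They do not depend on $\delta,\kappa,R,\theta_f$, or on points and charges.

\subsection{The GMN structure}

If only the light charges $\pm\gamma_j$ are kept, then \eqref{GMN} is an integral formula. We denote its value by
\begin{equation}
\cX^0_\gamma=\cX_\gamma^{\rm sf}e^{\Upsilon^0_\gamma},\qquad\Upsilon^0_\gamma=\sum_j\langle\gamma,\gamma_j\rangle I_j,
\end{equation}
where $I_j$ collects the integrals over $\ell_{\pm\gamma_j}$. The corresponding forms are $\varpi^0(\zeta)$ and $\omega^0_\alpha$.

\begin{dfn}\label{small}
A solution of \eqref{GMN} is \emph{small} if for all $\gamma$
\begin{equation}
|\Upsilon_\gamma-\Upsilon_\gamma^0|\le\nu\|\gamma\|,\qquad\nu:=\min\big(1,\,R|z_1|/\|\gamma_1\|,\dots,R|z_k|/\|\gamma_k\|\big).
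\end{equation}
Suppose that over an open subset of $B'$ there is a unique small solution at each point over a generic $u$. An HK structure over this subset is \emph{the GMN structure} if the following holds for all generic $\xi=(u,\vt)$ and all $\zeta\in e^{i\vt}\R_+$. The map
\begin{equation}\label{branch}
(u',\theta)\longmapsto T\big(\xi,(u',\vt)\big)\big(\cX(u',\theta,\zeta)\big),
\end{equation}
defined for generic $(u',\vt)$ near $\xi$, extends smoothly to a neighborhood of the fiber over $u$, and it pulls $\sigma$ back to $\varpi(\zeta)$.
\end{dfn}

The factor $T$, which we will show to converge, undoes the jumps of $\cX$. If the active walls are locally finite it is the identity, and the condition is literally \eqref{varpi}. When the $R|z_j|$ are large, $\cX^0$ is close to $\cX^{\rm sf}$. Every solution close to $\cX^{\rm sf}$, such as the one sought by iteration in \cite{GMN,Ne}, is then small.

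\section{The model geometry}\label{secmodel}

The smoothness of models of this kind is known \cite{GW,FZ}. What we need in addition are estimates with controlled dependence on $R$.

\subsection{The completed space}

For $r=k=d_1=1$ and $F=0$, the model is the Ooguri-Vafa space. Put $b=Rz_1$, $\theta=\theta_{e^1}$ and $\chi=\theta_{m_1}$, so that the monodromy is $\chi\mapsto\chi+\theta+\pi$. Then \cite[Section 4]{GMN}
\begin{equation}\label{OV}
\begin{gathered}
\omega^{\rm ov}_+=\frac1{2\pi}\dd b\wedge(\Theta-iV\dd\theta),\qquad\omega_3^{\rm ov}=\frac i2V\dd b\wedge\dd\bar b+\frac1{4\pi^2}\dd\theta\wedge\Theta,\\
V=\frac1{2\pi}\log\frac R{|b|}+\frac1\pi\sum_{m>0}\cos(m\theta)K_0(2\pi m|b|),\\
\Theta=\dd\chi-\frac{\arg b}{2\pi}\dd\theta+2\sum_{m>0}\sin(m\theta)|b|K_1(2\pi m|b|)\,\dd\arg b.
\end{gathered}
\end{equation}
We use the following facts (\cite[Proposition 3.2]{GW}, \cite[Section 4.1]{GMN}). The function $V$ extends over $b=0$, except for a positive pole at $b=\theta=0$. Over a disc on which $V>0$, the HK structure extends smoothly after adding a nodal fiber over $b=0$. The functions $b,\theta$ and the circle action translating $\chi$ extend as well. This action is free away from the node and has weights $(1,-1)$ at the node.

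In the variables $(b,\theta,\chi)$, the parameter $R$ enters only as an additive constant in $V$. Fix a value $R_*$ for which the potential $V_*$ is at least $1$ on $|b|\le2$. The resulting metric $g_*$ is Ricci-flat, hence real analytic in harmonic coordinates. So are its parallel forms and the harmonic functions $b,\theta$. We thus have one real analytic manifold $N^{\rm ov}$ over the $b$-plane, on which the forms \eqref{OV} are real analytic for every $R$.\\

In general, let $N_j$ be the $d_j$-fold cover of $N^{\rm ov}$ on which $\theta/d_j$ is defined modulo $2\pi$. We identify
\begin{equation}
b=Rz_j,\qquad\theta=d_j\theta_{e^j},\qquad\theta_{m_j}=d_j\chi.
\end{equation}
Let $N$ be the part over $B_{2\delta}$ of
\begin{equation}
N_1\times\dots\times N_k\times\C^{r-k}\times(S^1)^{2(r-k)},
\end{equation}
where the last factors have coordinates $Ra^i,\theta_{e^i},\theta_{m_i}$ for $i>k$. The group $G=\prod_j\Z/d_j$ acts on $N$ by $\chi\mapsto\chi+2\pi/d_j$ on $N_j$.

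\begin{dfn}
The completed space is $\cM:=N/G$.
\end{dfn}

The monodromy $\theta_{m_j}\mapsto\theta_{m_j}+d_j^2\theta_{e^j}+d_j\pi$ is that of the twisted characters, so $\cM$ restricts to $\cM'$ over $B'$. If all $d_j=1$, then $\cM=N$ is a manifold. For $k=1$, the $d_1$ nodes of $N_1$ give $d_1$ loci of transverse type $A_{d_1-1}$. From now on we work on $N$, and all constructions will be $G$-equivariant.

\begin{prop}\label{model}
For $\delta$ small and $R$ large, the $\omega_\alpha^0$ extend to a real analytic, positive definite HK structure on $N$. Each point over $B_{3\delta/2}$ is the center of $I_3$-holomorphic coordinates $w$ with the following property. The coefficients of the $\omega^0_\alpha$, as functions of $w$ and $\tilde w=\bar w$, extend holomorphically to $|w|,|\tilde w|<1/R$. There they differ from those of flat space by $o(1)$ as $R\to\infty$, uniformly in the point.
\end{prop}

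\begin{proof}
The function $\cX^0_{m_j}$ is the $d_j$-th power of the magnetic twistor coordinate of $N_j$, multiplied by $\exp(\pi R\,\partial_jF/\zeta+\pi R\zeta\,\overline{\partial_jF})$. Hence
\begin{equation}\label{split}
\omega_\alpha^0=\sum_j\omega^{\rm ov}_{\alpha,j}+\omega_\alpha^{\rm reg}.
\end{equation}
The last term is built from $R\,\dd a^i$, $R\,\dd\bar a^i$, $\dd\theta_{e^i}$ and the $\dd\theta_{m_i}$ with $i>k$. Its coefficients are affine in $\partial^2F$ and its conjugate. So the $\omega^0_\alpha$ are real analytic on $N$.

Over $B'$ we use the formula for mutually local corrections (\cite[Section 3]{CT}, \cite[Section 3.1]{AST}). It says that the forms define an HK structure wherever the matrix
\begin{equation}
\mathbf V=\im\partial^2F+\operatorname{diag}(d_1^2V_1,\dots,d_k^2V_k,0,\dots,0)
\end{equation}
is invertible, with metric
\begin{equation}\label{g0}
g^0=\mathbf V_{ii'}\Big(R^2\dd a^i\dd\bar a^{i'}+\frac{\dd\theta_{e^i}\dd\theta_{e^{i'}}}{4\pi^2}\Big)+\frac{(\mathbf V^{-1})^{ii'}}{4\pi^2}\,\widehat\Theta_i\widehat\Theta_{i'}.
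\end{equation}
Here $\widehat\Theta_i+\re(\partial_i\partial_{i'}F)\dd\theta_{e^{i'}}$ equals $d_i\Theta_i$ for $i\le k$, and $\dd\theta_{m_i}$ for $i>k$.

By \eqref{OV} we have $V\ge\frac1{2\pi}\log\frac{R}{1+|b|}-C$. Therefore $V_j\ge\frac1{2\pi}\log\frac1\delta-C$ when $R\ge1/\delta$. For small $\delta$, (N1) then shows that $\mathbf V$ is uniformly comparable to $\operatorname{diag}(V_1,\dots,V_k,1,\dots,1)$. So $g^0$ is uniformly comparable to the product of the Ooguri-Vafa metrics and a flat metric.

On $N_j$, cover $|b|\le1$ by finitely many fixed analytic charts. In this region $V_*\le V\le C(\log R)V_*$. Around points with $|b|\ge1$ use the coordinates $(b,\theta,\chi)$, and note that there $1\le V\le C\log R$. In the resulting product charts, the eigenvalues of $g^0$ lie between $(C\log R)^{-1}$ and $C\log R$. By continuity, the triple is then non-degenerate and defines a positive definite HK structure over $D$ as well. By \eqref{OV} and \eqref{split}, its coefficients extend holomorphically to complex balls of a fixed radius, with bound $C\log R$.

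Now make the triple standard at the given point by a linear change of coordinates. This change and its inverse have norm at most $(\log R)^C$. On the complex ball of radius $10/R$, the coefficients then vary by at most $(\log R)^C/R$. There $\ker\omega_+^0$ is an integrable holomorphic distribution within $o(1)$ of a constant one. Projecting along its leaves gives $I_3$-holomorphic coordinates that differ from the linear ones by $o(1/R)$. The Cauchy estimates finish the proof.
\end{proof}

We regard a neighborhood of the diagonal in $N\times\overline N$, where $N$ carries $I_3$, as the complexification of $N$. It has coordinates $(w,\tilde w)$, and its conjugation exchanges the two factors. The form $\omega_+^0$ is pulled back from the first factor, and $\overline\omega{}^0_+$ from the second.

Let $J(\zeta)$ be the complex structure on $N$ for which $\varpi^0(\zeta)$ has type $(2,0)$. Every $J(\zeta)$-holomorphic function is $g^0$-harmonic, so the next lemma applies uniformly in $\zeta$.

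\begin{lem}\label{harm}
Let $\rho\le1/R$. A bounded harmonic function $f$ on $|w|<\rho$ extends holomorphically to $|w|,|\tilde w|<c\rho$, with bound $C\sup|f|$. The extension preserves holomorphic dependence on parameters.
\end{lem}

\begin{proof}
Rescale the ball to radius $1$. By Proposition \ref{model}, the Laplacian is uniformly elliptic, and its coefficients are bounded on a fixed complex ball. The interior analyticity estimates \cite{MN} give $|\partial^\alpha f(0)|\le C^{|\alpha|+1}\alpha!\sup|f|$. The extension is the Taylor series, which is a bounded linear function of $f$.
\end{proof}

\subsection{Holomorphic functions on the completed space}\label{sechol}

For $(u,\vt)\in B'\times\R$, define $\varphi_j\in(-\pi,\pi]$ by $e^{i\vt}=-e^{i\varphi_j}z_j/|z_j|$. The walls of $\gamma_j$ and $-\gamma_j$ are $\varphi_j=0$ and $\varphi_j=\pi$. These walls cut $B'\times\R$ into the chambers
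\begin{equation}
E^\ve=\{0<\ve_j\varphi_j<\pi\text{ for all }j\},\qquad\ve\in\{\pm\}^k.
\end{equation}
On each chamber we identify $\Gamma$ with $\Lambda$ using the branch $\arg z_j=\vt-\varphi_j-\pi$. We write $\cK_j=\cK_{\gamma_j}$.

With this identification, \emph{passing from $\ve_j=-$ to $\ve_j=+$ acts by $\cK_j$, through either wall}. At $\varphi_j=0$ this is the usual jump. At $\varphi_j=\pi$, increasing $\vt$ leads from $+$ to $-$. It applies $\cK_{-\gamma_j}$ and increases $\arg z_j$ by $2\pi$. With $l=\langle\gamma,\gamma_j\rangle$, the combined effect is
\begin{equation}\label{mono}
X_\gamma\longmapsto X_\gamma(-X_{\gamma_j})^l(1-X_{\gamma_j}^{-1})^l=X_\gamma(1-X_{\gamma_j})^l,
\end{equation}
which is $\cK_j^{-1}$.

\begin{lem}\label{light}
Put $v(t)=2\pi R|z_j|\cosh t$ and $q(t)=\exp(i\theta_{\gamma_j}-v(t))$. For $0<|\varphi_j|<\pi$,
\begin{gather}
\big|I_j+\tfrac12\sgn(\varphi_j)\log|1-q(s)|\big|\le C(1+|s|),\label{I1}\\
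|I_j|\le C\Big(1+\log^+\frac1{R|z_j|}\Big).\label{I2}
\end{gather}
The bound \eqref{I2} also holds for the analytic continuation of $I_j$ by an angle $\pi/4$ past either wall.
\end{lem}

\begin{proof}
Let $\cL(t)=\log(1-q(t))$ and $\varphi=\varphi_j$. Parametrizing $\ell_{\pm\gamma_j}$ by $\zeta'=\mp e^tz_j/|z_j|$ gives
\begin{equation}
I_j=\frac i{2\pi}\int_\R\frac{\re\cL(t)}{\sinh(t-s-i\varphi)}\dd t-\frac1{2\pi}\int_\R\im\cL(t)\coth(t-s-i\varphi)\,\dd t.
\end{equation}
The function $\cL$ is even, and $|\cL'|\le v/(e^v-1)\le1$. The two kernels
\[
\frac1{\sinh(x-i\varphi)}\qquad\text{and}\qquad\coth(x-i\varphi)-\sgn x
\]
are bounded by $1/|\sinh x|$. Their integrals over $\R$ are $i\pi\sgn\varphi$ and $i(\pi\sgn\varphi-2\varphi)$. Replacing $\cL(t)$ by $\cL(s)$ against these kernels therefore costs $O(1)$, and we obtain
\begin{equation}
I_j=-\frac12\sgn(\varphi)\log|1-q(s)|+\frac1{2\pi}\int_{-s}^s\im\cL(t)\,\dd t+O(1).
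\end{equation}
Both bounds follow from $|\im\cL|\le\frac\pi2e^{-v}$ and $1-e^{-v}\le|1-q|\le2$. The continuation past a wall adds $\pm\log(1-\cX^{\rm sf}_{\pm\gamma_j})$, with $|\cX^{\rm sf}_{\pm\gamma_j}|\le e^{-v(s)/\sqrt2}$ in the range considered. This term also satisfies \eqref{I2}.
\end{proof}

Define
\begin{equation}
(x_j,y_j)=\begin{cases}\big(e^{I_j},\ (1-\cX^{\rm sf}_{\gamma_j})e^{-I_j}\big)&\text{if }\ve_j=-,\\[2pt] \big((1-\cX_{\gamma_j}^{\rm sf})e^{I_j},\ e^{-I_j}\big)&\text{if }\ve_j=+,\end{cases}
\end{equation}
and for $\gamma\in\Lambda$ put
\begin{equation}
\widehat\cX_\gamma=\cX_\gamma^{\rm sf}\prod_{\langle\gamma,\gamma_j\rangle\ge0}x_j^{\langle\gamma,\gamma_j\rangle}\prod_{\langle\gamma,\gamma_j\rangle<0}y_j^{-\langle\gamma,\gamma_j\rangle}.
\end{equation}
Let $\ve(\gamma)_j=-$ if $\langle\gamma,\gamma_j\rangle\ge0$, and $\ve(\gamma)_j=+$ otherwise. Then $\widehat\cX_\gamma$ is obtained by moving $\cX^0$ to the chamber $\ve(\gamma)$ with the maps $\cK_j^{\pm1}$, and evaluating $X_\gamma$.

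\begin{prop}\label{theta}
$\widehat\cX_\gamma$ extends to a $J(\zeta)$-holomorphic function on all of $N$. It is holomorphic in $\log\zeta$, and
\begin{equation}\label{thetabound}
|\widehat\cX_\gamma|\le|\cX_\gamma^{\rm sf}|\exp\big(C\|\gamma\|(1+|s|+\delta R\cosh s)\big).
\end{equation}
\end{prop}

\begin{proof}
The function $\cX^0$ jumps by $\cK_j$ across both walls. Hence $\widehat\cX_\gamma$ has no jumps, and it is $J(\zeta)$-holomorphic over $B'$. With $v=v(s)$ and $q=q(s)$ we have
\[
|\cX^{\rm sf}_{\gamma_j}-q|\le(e^v-1)+(1-e^{-v})=(e^v+1)(1-e^{-v}),
\]
so that $|1-\cX^{\rm sf}_{\gamma_j}|\le3e^v|1-q|$. By \eqref{I1}, in every chamber
\[
|x_j|,\ |y_j|\le|1-q|^{1/2}e^{C(1+|s|)+v}.
\]
This gives \eqref{thetabound}.

The preimage of $D$ in $N$ is a finite union of immersed submanifolds of real codimension $2$. It can therefore be cut off by functions whose differentials tend to $0$ in $L^1_{\rm loc}$. So the bounded function $\widehat\cX_\gamma$ solves the Cauchy-Riemann equations weakly on $N$, and hence is holomorphic. Holomorphy in $\log\zeta$ extends to the points over $D$ by continuity and the local bound.
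\end{proof}

\section{The contribution of the heavy charges}\label{secheavy}

\subsection{Convergence of wall-crossing products}

The central charge has a monodromy invariant limit $Z(u_0)$. On $B_{2\delta}$ we have $\|Z(u)-Z(u_0)\|\le C\delta'$, where $\delta':=\delta|\log\delta|$. We call $\gamma\ne0$ \emph{heavy} if $|Z_\gamma(u_0)|\ge c_0\|\gamma\|/2$. For small $\delta$, all active charges other than the $\pm\gamma_j$ are heavy. Heavy charges satisfy $Z_\gamma(u)/Z_\gamma(u_0)=1+O(\delta')$.

Let $h=\pi/10$ and $\vt_n=\vt_0+nh$. We choose $\vt_0$ so that no $\vt_n$ is the argument of a non-zero $Z_\gamma(u_0)$. The sectors
\begin{equation}
\Sigma_n=\{|\vt-\vt_n|<h\}
\end{equation}
cover $\C^\times$, with overlaps $A_n=\Sigma_n\cap\Sigma_{n+1}=\{\vt_n<\vt<\vt_{n+1}\}$. Define
\begin{equation}
\begin{gathered}
\deg_n\gamma=-\re\big(e^{-i\vt_n}Z_\gamma(u_0)\big),\\
\mathcal C_n=\{0\}\cup\big\{\gamma\in\Lambda\otimes\R\;:\;\deg_n\gamma\ge c_0\|\gamma\|/4,\ \ |\arg(-Z_\gamma(u_0))-\vt_n|\le3h\big\}.
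\end{gathered}
\end{equation}
This is a closed strictly convex cone. It contains every heavy charge whose wall meets $\{u\in B_{2\delta},\ |\vt-\vt_n|<2h\}$. Since $4h<\pi/2$, for small $\delta$ we have
\begin{equation}\label{decay}
|\cX^{\rm sf}_\gamma|\le e^{-cR\|\gamma\|\cosh s}\qquad(\gamma\in\mathcal C_n,\ \zeta\in\Sigma_n).
\end{equation}

We use logarithmic coordinates $Y\in\operatorname{Hom}(\Lambda,\C)$ on the twisted torus, so that $X_\gamma=\pm e^{Y_\gamma}$ with signs fixed by the frame. Let
\begin{equation}
U_L=\{Y:\re Y_\gamma\le-L\|\gamma\|\text{ for all }\gamma\in\mathcal C_n\},\qquad\lambda_t(Y)=Y-t\deg_n.
\end{equation}
For $t\ge0$, the map $\lambda_t$ preserves $U_L$ and the Poisson structure. It commutes with the $\cK_j$, because $\deg_n\gamma_j=0$.

\begin{dfn}
A formal automorphism is \emph{controlled} if it is a coefficientwise limit of finite compositions of maps $\cK_\gamma^l$ with $\gamma\in\mathcal C_n\setminus\{0\}$ and $|l|\le e^{c_1\|\gamma\|}$, in which each $\gamma$ occurs at most twice.
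\end{dfn}

\begin{lem}\label{conv}
There are $L_0$ and $C$ such that the following holds for every controlled $S$.
\begin{itemize}
\item[(a)] For $L\ge L_0$, the series of $S$ converges on $U_L$, and $S$ is there the uniform limit of the finite compositions. It preserves $\sigma$, and $\|S(Y)-Y\|\le e^{-L/2}$.
\item[(b)] Let $S_t=\lambda_t^{-1}S\lambda_t$. There is a unique series $H=\sum c_\gamma X_\gamma$, over the lattice points of $\mathcal C_n$ not in $\Gamma_f$, such that $\partial_tS_t=V_{H\circ\lambda_t}\circ S_t$. Its coefficients satisfy $|c_\gamma|\le e^{C\|\gamma\|}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $S$ first be a finite composition. On $U_{L-1}$, a factor $\cK_\gamma^l$ moves $Y$ by at most $C\|\gamma\|e^{(c_1+1-L)\|\gamma\|}$. For large $L$, twice the sum of these numbers over $\gamma\ne0$ is less than $e^{-L/2}$. So a point of $U_L$ stays in $U_{L-1}$ under all partial compositions, and the estimate in (a) holds. The same applies to inverses.

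For one factor, the Hamiltonian in (b) is a fixed multiple of $l\deg_n(\gamma)\log(1-X_\gamma)$. For a composition, it is the sum of these functions, each composed with the inverse of the product of the later factors. This sum is bounded on $U_L$, for a fixed large $L$, independently of $S$.

The compact torus $\re Y=-(4L/c_0)\deg_n$ lies in $U_L$. Taking Fourier coefficients on it bounds the coefficients of $X_\gamma$ in $H$ and in $S(Y)-Y$ by $e^{C\|\gamma\|}$. The terms of $H$ with $\gamma\in\Gamma_f$ have zero Hamiltonian vector field and can be dropped. The other terms are determined by $V_H$. The bounds therefore pass to coefficientwise limits, and they give uniform convergence after $L_0$ is increased.
\end{proof}

Let $E_n^\ve$ be the part of $E^\ve$ where $u\in B_{2\delta}$ and $|\vt-\vt_n|<2h$. It is convex in the coordinates $(|z_j|,\varphi_j,a^{k+1},\dots,a^r,\vt)$. Its relevant charges are heavy and lie in $\mathcal C_n$, so $T$ is defined on it.

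\begin{lem}\label{paths}
Let $\delta$ be small, and let $\xi,\xi'\in E_n^\ve$ be generic points with $|\vt-\vt_n|<3h/2$. Then $T(\xi',\xi)$ is controlled.
\end{lem}

\begin{proof}
Consider the length element
\[
\dd l=\sum_j\big(\big|\log|z_j|\big|\,\big|\dd|z_j|\big|+\delta'|\dd\varphi_j|\big)+\sum_{i>k}|\dd a^i|.
\]
By (N1), $\|\dd Z\|\le C(\dd l+\delta'|\dd\vt|)$. Hence $|\dd\arg Z_\gamma|\le C(\dd l+\delta'|\dd\vt|)$ for all heavy $\gamma$ at once. For a large constant $C'$, the function $\vt-\arg Z_\gamma$ is therefore strictly monotone along any path on which $\vt$ is monotone and $|\dd\vt|>C'\dd l$.

Move the coordinates other than $\vt$ along the straight segment from $\xi$ to $\xi'$. This segment has length $O(\delta')$. Meanwhile let $\vt$ first increase and then decrease, at least at the above rate. The overshoot needed is $O(\delta')$, so the path stays in $E_n^\ve$. It meets each heavy wall at most twice, and transversally. These properties persist under small perturbations. A generic perturbation avoids the non-generic points of the walls, which form countably many subsets of codimension at least $2$. The path is then admissible, and (N2) gives the claim.
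\end{proof}

\subsection{Stokes automorphisms at the discriminant}

By the choice of $\vt_0$, any finite set of heavy walls misses some neighborhood of $(u_0,\vt_n)$. Such neighborhoods can be chosen to meet $E^\ve$ in a connected set. So the following limits exist coefficientwise, where $\xi_n\to(u_0,\vt_n)$ through generic points of $E^\ve$:
\begin{equation}
T^\ve_n(\xi)=\lim T(\xi,\xi_n),\qquad S_n^\ve=\lim T(\xi_{n+1},\xi_n).
\end{equation}
Here $\xi=(u,\vt)\in E^\ve$ is generic, with $|\vt-\vt_n|<h$. Both limits are controlled, and
\begin{equation}\label{cocycle}
T_n^\ve(\xi)=T^\ve_{n+1}(\xi)\circ S_n^\ve\qquad(\vt_n<\vt<\vt_{n+1}).
\end{equation}
If $u$ is generic and $\xi$ lies on a light wall, then $\xi$ lies on no heavy wall and on no other light wall. In that case $T_n^\ve(\xi)$ is defined as a limit for both adjacent chambers.

We call the cosets of $\bigoplus_j\Z\gamma_j$ in $\Lambda$ \emph{classes}. The functions $\deg_n$ and $\langle\cdot,\gamma_j\rangle$ are constant on each class. In particular, each class meets $\mathcal C_n$ in a finite set. The maps $\cK_j$ act class by class on series whose part in each class is a monomial times a rational function of $X_{\gamma_1},\dots,X_{\gamma_k}$. The next identities are meant in this sense.

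\begin{lem}\label{conj}
Let $\ve$ and $\ve'$ differ only in that $\ve_j=-$ and $\ve'_j=+$. For $\xi$ over a generic point and on either wall between the two chambers,
\begin{equation}\label{conjeq}
T_n^{\ve'}(\xi)\circ\cK_j=\cK_j\circ T_n^\ve(\xi),\qquad S_n^{\ve'}\circ\cK_j=\cK_j\circ S_n^\ve.
\end{equation}
The Hamiltonians $H_n^\ve=\sum c^\ve_{n,\gamma}X_\gamma$ attached to the $S^\ve_n$ by Lemma \ref{conv} satisfy $H_n^{\ve'}\circ\cK_j=H_n^\ve$.
\end{lem}

\begin{proof}
Let $O$ be the union of $E_n^\ve$, $E_n^{\ve'}$ and one of the two walls between them. It is simply connected. Its relevant charges are heavy, except for exactly one of $\pm\gamma_j$, and they lie in a strictly convex cone.

Consider two paths from a point of $E_n^\ve$ near $(u_0,\vt_n)$ to a point of $E^{\ve'}_n$ near $\xi$. One crosses the light wall near its start, and the other near its end. Modulo terms of arbitrarily large degree, both crossings contribute $\cK_j$, by \eqref{mono}. So (N3) gives the first identity after expansion in powers of $X_{\pm\gamma_j}$. A rational function is determined by its expansion, so the identity holds as stated. The second one follows in the same way, with $(u_0,\vt_{n+1})$ in place of $\xi$.

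Since $\lambda_t$ commutes with $\cK_j$, the series $H_n^{\ve'}\circ\cK_j-H_n^\ve$ has zero Hamiltonian vector field. It therefore consists of monomials with $\gamma\in\Gamma_f$. But $\cK_j$ acts trivially on the classes containing such monomials, and neither Hamiltonian has any.
\end{proof}

\subsection{Hamiltonians on the completed space}

\begin{prop}\label{ham}
For $\zeta\in\Sigma_n$ and $t\ge0$, the series
\begin{equation}
\mathcal H_{n,t}=\sum_\gamma c_{n,\gamma}^{\ve(\gamma)}e^{-t\deg_n\gamma}\,\widehat\cX_\gamma
\end{equation}
defines a $G$-invariant, $J(\zeta)$-holomorphic function on $N$, which is holomorphic in $\zeta$. It has the following properties.
\begin{itemize}
\item[(a)] $|\mathcal H_{n,t}|\le e^{-ct}e^{-cR\cosh s}$.
\item[(b)] On $E^\ve$ it equals $H_n^\ve\circ\lambda_t\circ\cX^0$, summed class by class.
\item[(c)] $\mathcal H_{n+10,t}(p,-1/\bar\zeta)=\overline{\mathcal H_{n,t}(p,\zeta)}$. In particular, it depends only on $n$ modulo $20$.
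\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{conv}, \eqref{thetabound} and \eqref{decay}, the term with charge $\gamma$ is at most
\[
e^{-ct}\exp\Big(\|\gamma\|\big(C+C|s|+(C\delta-c)R\cosh s\big)\Big).
\]
For $\delta$ small and $R$ large, this gives convergence and (a). By Lemma \ref{conj}, the part of $H_n^\ve\circ\lambda_t\circ\cX^0$ in the class of $\gamma$ may be computed after moving $\cX^0$ to any other chamber. Choosing the chamber $\ve(\gamma)$ gives (b).

For (c), consider the antiholomorphic involution $\varrho$ of $\mathbb T_u$ with $\varrho^*X_\gamma=\overline X_{-\gamma}$. It satisfies
\[
\varrho^*\sigma=\bar\sigma,\qquad\varrho\cK_\gamma\varrho=\cK_{-\gamma},\qquad\cX^0(-1/\bar\zeta)=\varrho\,\cX^0(\zeta).
\]
Since $\Omega$ is even, shifting a path by $\pi$ in $\vt$ conjugates $T$ by $\varrho$. Also $\deg_{n+10}(-\gamma)=\deg_n\gamma$. The expression in (b) does not depend on the trivialization of $\Gamma$, so (c) follows from the uniqueness in Lemma \ref{conv}(b).
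\end{proof}

\section{Ooguri-Vafa-like smoothing}\label{secsmooth}

\subsection{A Riemann-Hilbert problem in the complexification}

Define complex vector fields $v_{n,t}$ on $N$ by $\iota_{v_{n,t}}\omega_3^0=\frac12\dd\mathcal H_{n,t}$. We claim that
\begin{equation}\label{lift}
\iota_{v_{n,t}}\varpi^0(\zeta)=\dd\mathcal H_{n,t}.
\end{equation}
This is a pointwise statement. In a standard frame we have $\omega_3^0=\frac i2\sum\dd w_i\wedge\dd\bar w_i$, and $\varpi^0(\zeta)$ is a sum of blocks
\[
-\frac i{2\zeta}\,\alpha\wedge\beta,\qquad\alpha=\dd w_1+\zeta\dd\bar w_2,\quad\beta=\dd w_2-\zeta\dd\bar w_1.
\]
The forms $\alpha,\beta$ of the various blocks span the $(1,0)$-forms of $J(\zeta)$. The vector $i(\partial_{\bar w_1}-\zeta\partial_{w_2})$ contracts $\omega_3^0$ to $\alpha/2$ and $\varpi^0$ to $\alpha$. The vector $i(\partial_{\bar w_2}+\zeta\partial_{w_1})$ does the same with $\beta$. This proves \eqref{lift}.

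By Lemma \ref{harm} and Proposition \ref{ham}, $v_{n,t}$ extends holomorphically to distance $c/R$ from the diagonal in $N\times\overline N$, with bound $e^{-ct}e^{-cR\cosh s}$. Let $\Psi_n(\zeta)$ be its flow from $t=+\infty$ to $t=0$. On a neighborhood of half that size, $\Psi_n(\zeta)$ is holomorphic in the point and in $\zeta$, and
\begin{equation}\label{Psi}
|\Psi_n(\zeta)-\mathrm{id}|\le e^{-cR\cosh s},\qquad\Psi_n(\zeta)^*\varpi^0(\zeta)=\varpi^0(\zeta).
\end{equation}
The second identity follows from \eqref{lift}. By Proposition \ref{ham}(c), conjugation exchanges $\Psi_n(\zeta)$ and $\Psi_{n+10}(-1/\bar\zeta)$.

\begin{prop}\label{RH}
Let $q=(q',q'')$ lie within $R^{-2}$ of a real point over $B_{5\delta/4}$. There is a unique collection of holomorphic maps $P_n=(P_n',P_n''):\Sigma_n\to N\times\overline N$, $n\in\Z/20$, that stay within $R^{-3}$ of $q$ and satisfy
\begin{equation}
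P_{n+1}(\zeta)=\Psi_n(\zeta)\big(P_n(\zeta)\big)\ \text{ on }A_n,\qquad\lim_{\zeta\to0}P_n'=q',\qquad\lim_{\zeta\to\infty}P_n''=q''.
\end{equation}
It is holomorphic in $q$, and equivariant under $G$ and under conjugation. For some constant $c_2>0$, in the coordinates of Proposition \ref{model},
\begin{equation}\label{Pbound}
|P_n'-q'|\le e^{-c_2R}\min(1,|\zeta|),\qquad|P_n''-q''|\le e^{-c_2R}\min(1,|\zeta|^{-1}).
\end{equation}
\end{prop}

\begin{proof}
We start with the linear problem. Let $f_n$ be holomorphic on $A_n$, with $\|f\|=\sup_{n,\zeta}|f_n|\cosh^2s$ finite. Choose a ray in each $A_m$, and for $\zeta$ between the rays in $A_{n-1}$ and $A_n$ put
\begin{equation}
g_n(\zeta)=\frac1{2\pi i}\sum_m\int\frac{\zeta f_m(\zeta')}{\zeta'-\zeta}\frac{\dd\zeta'}{\zeta'}.
\end{equation}
Moving the rays continues $g_n$ to $\Sigma_n$, and $g_{n+1}-g_n=f_n$. For any given $\zeta\in\Sigma_n$ we can put all rays at angular distance at least $h/4$ from $\zeta$, at the cost of at most one residue $\pm f_m(\zeta)$. Hence $|g_n|\le C\|f\|\min(1,|\zeta|)$. By Liouville's theorem, $g$ is the only bounded solution that tends to $0$ at $\zeta=0$. The kernel $\dd\zeta'/(\zeta'-\zeta)$ gives the analogous solution normalized at $\infty$.

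Let $\mathcal S$ be the operator that applies the first solution to the $w$-components and the second to the $\tilde w$-components. With $P_n=q+g_n$, the problem becomes
\[
g=\mathcal S\Big(\big((\Psi_n-\mathrm{id})(q+g_n)\big)_n\Big).
\]
By \eqref{Psi} and the Cauchy estimates, the right-hand side is a contraction of the ball $\sup|g_n|\le R^{-2}$. Its size and its Lipschitz constant are both at most $e^{-cR}$. This gives existence, uniqueness, holomorphy in $q$, and \eqref{Pbound}. The problem is stated without reference to coordinates. Uniqueness therefore gives independence of the chart, and equivariance.
\end{proof}

\subsection{The corrected HK structure}

We now regard $P_n(\zeta)$ as a map $q\mapsto P_n(q,\zeta)$, and define
\begin{equation}\label{newvarpi}
\varpi(\zeta):=P_n(\zeta)^*\varpi^0(\zeta)\qquad(\zeta\in\Sigma_n).
\end{equation}

\begin{prop}\label{HK}
Over $B_\delta$ we have $\varpi(\zeta)=-\frac i{2\zeta}\omega^0_++\omega_3-\frac{i\zeta}2\overline\omega{}^0_+$, where $\omega_3=\omega_3^0+\eta$ and $|\nabla^l\eta|\le C_le^{-cR}$ with respect to $g^0$. The triple $(\omega_1^0,\omega_2^0,\omega_3)$ is a $G$-invariant, real analytic, positive definite HK structure.
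\end{prop}

\begin{proof}
By \eqref{Psi}, the forms \eqref{newvarpi} agree on overlaps, so $\varpi$ is holomorphic in $\zeta\in\C^\times$. By \eqref{Pbound} and the Cauchy estimates in $q$, it has at most simple poles at $0$ and $\infty$. The form $\omega^0_+$ comes from the first factor and $P'_n\to q'$, so the polar part at $0$ is unchanged. The same holds at $\infty$.

The constant term $\omega_3$ is the average of $\varpi$ over $|\zeta|=1$. It is closed, and it is real on $N$ by equivariance. The bounds on $\eta$ follow from \eqref{Pbound} and the Cauchy estimates.

It remains to check the algebraic conditions, as in the twistor theorem \cite{HKLR}. The form $\varpi^0(\zeta)$ has rank $2r$, also on the complexification. So $\varpi(\zeta)$ has rank at most $2r$. With respect to $T^{1,0}\oplus T^{0,1}$ for $I_3$, its matrix is
\[
\begin{pmatrix}-\frac i{2\zeta}Q+Q_{20}&Q_{11}\\[2pt]-Q_{11}^T&-\frac{i\zeta}2\overline Q+\overline Q_{20}\end{pmatrix}.
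\]
Here $Q$ is the invertible matrix of $\omega_+^0$, and $Q_{20},Q_{11}$ are the blocks of $\omega_3$. For small $\zeta$ the upper left block is invertible, so its Schur complement vanishes:
\[
-\tfrac{i\zeta}2\overline Q+\overline Q_{20}+Q_{11}^T\big(-\tfrac i{2\zeta}Q+Q_{20}\big)^{-1}Q_{11}=0.
\]
Letting $\zeta\to0$ gives $Q_{20}=0$, and then $\overline Q=4Q_{11}^TQ^{-1}Q_{11}$. Thus $\omega_3$ has type $(1,1)$. It is positive because $\eta$ is small.

In a unitary frame for $\omega_3$ we have $Q_{11}=\frac i2\cdot1$, so $\overline QQ=-1$. The skew matrix $Q$ is therefore unitary, and it is standard in a suitable unitary frame. Hence the three forms are the fundamental forms of an almost hyper-Hermitian structure. Such a structure is HK when the three forms are closed \cite[Lemma 6.8]{Hi}.
\end{proof}

\subsection{Relation to the GMN equations}

Let $N^\kappa$ be the part of $N$ over $B^\kappa:=\{u\in B_\delta:|z_j|>e^{-\kappa R}\text{ for all }j\}$.

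\begin{prop}\label{exist}
For $\kappa$ small and $R$ large, there is a $G$-equivariant diffeomorphism $\Phi(u,\theta)=(u,\theta+\Delta\theta)$ of $N^\kappa$ with $\|\Delta\theta\|\le e^{-7\kappa R}$ and the following properties. The GMN equations have a small solution at $\Phi(p)$ for every $p$ over a generic point. For these solutions, the maps \eqref{branch} extend smoothly and pull $\sigma$ back to $\Phi_*\varpi(\zeta)$.
\end{prop}

\begin{proof}
\emph{Step 1: complexified model coordinates.} Let $p\in N^\kappa$ lie over $u$, and let $\zeta\in\Sigma_n$. Assume that $(u,\vt)$ is within an angle $\pi/8$ of $E^\ve$. Let $Y^\ve$ be the continuation of $\log\cX^0$ from that chamber.

By \eqref{OV} and \eqref{g0}, near $p$ we have $|\dd a^i|\le C/R$. The differentials of the angles, and the coordinate vector fields of the fibers, have norm at most $Ce^{\kappa R}$. So on the ball of radius $e^{-2\kappa R}$ around $p$, the angles and the $\log z_j$ vary by $o(1)$. On this ball write
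\begin{equation}\label{Yf}
Y^\ve=\pi RZ/\zeta+\pi R\zeta\overline Z+f.
\end{equation}
The function $f$ is harmonic, because the other terms are. By \eqref{I2} it is bounded by $C(1+\kappa R)$, uniformly in $\zeta$. By Lemma \ref{harm} it extends with such a bound to a complex ball of radius $ce^{-2\kappa R}$. On that ball $Z$ depends only on $w$, and $\overline Z$ only on $\tilde w$. For small $\kappa$, it follows as in \eqref{decay} that $Y^\ve$ takes values in $U_L$ with $L=cR\cosh s$.

We take $\kappa\le c_2/10$, and small enough that $e^{-L/2}\le e^{-7\kappa R}$. The factors $\min(1,|\zeta|^{\pm1})$ in \eqref{Pbound} compensate for the poles in \eqref{Yf}. So on half of the complex ball, uniformly in $\zeta$,
\begin{equation}\label{close}
\big\|Y^\ve(P_n(q,\zeta),\zeta)-Y^\ve(q,\zeta)\big\|\le CRe^{(2\kappa-c_2)R}\le e^{-7\kappa R}.
\end{equation}

The map $Y^\ve$ pulls $\sigma$ back to $\varpi^0(\zeta)$, and so it is a submersion to a leaf. By \eqref{lift} and Proposition \ref{ham}(b), it carries $v_{n,t}$ to $V_{H^\ve_n\circ\lambda_t}$. The flow of the latter from $t=\infty$ to $t=0$ is $S_n^\ve$. Hence
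\begin{equation}\label{inter}
Y^\ve\circ\Psi_n(\zeta)=S_n^\ve\circ Y^\ve.
\end{equation}

\emph{Step 2: corrected coordinates.} Let $\xi=(u,\vt')\in E^\ve$ be generic, with $|\vt'-\vt_n|<h$. For $p$ near the fiber over $u$, and $\zeta\in\Sigma_n$ with $|\vt-\vt'|<h$, put
\begin{equation}
Y^\xi(p,\zeta)=T_n^\ve(\xi)\Big(Y^\ve\big(P_n(p,\zeta),\zeta\big)\Big).
\end{equation}
By \eqref{cocycle} and \eqref{inter}, this does not depend on the choice of $n$. It is real analytic in $p$ and holomorphic in $\zeta$. It pulls $\sigma$ back to $\varpi(\zeta)$, and it is within $2e^{-7\kappa R}$ of $Y^\ve(p,\zeta)$. For nearby generic points of the same chamber we have
\begin{equation}\label{transport}
Y^\xi=T(\xi,\xi')\circ Y^{\xi'}.
\end{equation}

For $p$ over a generic $u$, define $\cX(p,\zeta)$ by $\log\cX=Y^{(u,\vt)}(p,\zeta)$ with $\vt=\arg\zeta$. On the remaining rays we use one-sided limits in $\xi$. By \eqref{transport}, $Y^{(u,\vt')}$ changes by $\prod_{\ell_\gamma=\ell}\cK_\gamma^{\Omega(\gamma;u)}$ when $\vt'$ crosses a heavy ray $\ell$.

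The same is true for a light ray $\ell_\gamma$, $\gamma=\pm\gamma_j$, where we use a frame that is continuous across the ray. The two model charts differ by $\cK_\gamma$, so it suffices to show that \eqref{conjeq} holds analytically at $Y=Y^\ve(P_n(p,\zeta),\zeta)$. Within an angle $h$ of the ray we have $|X_\gamma|\le e^{-\pi R|z_j|\cosh s}$, both at $\lambda_tY$ and at its image under $T_n^\ve(\xi)$, for all $t\ge0$. This holds because $e^{-7\kappa R}$ is much smaller than $R|z_j|$. Moreover, $\lambda_tY$ and $\cK_\gamma\lambda_tY$ lie in $U_L$. So both sides of \eqref{conjeq}, evaluated at $\lambda_tY$, are real analytic in $t\geq0$. For large $t$ they are the sums of their formal expansions and agree. Hence they agree at $t=0$.

\emph{Step 3: the integral equation.} Fix $p$ over a generic $u$, and fix a charge $\gamma$. For each active $\gamma'$ let
\[
j_{\gamma'}(\zeta)=\Omega(\gamma';u)\langle\gamma',\gamma\rangle\log\big(1-\cX_{\gamma'}(\zeta)\big)\qquad(\zeta\in\ell_{\gamma'}).
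\]
This is unambiguous, since charges on one ray have zero pairing. By Step 2, $j_{\gamma'}$ continues holomorphically to angular distance $h/2$ from the ray, and it decays rapidly at $0$ and $\infty$. For heavy $\gamma'$ it is bounded there by $\|\gamma\|e^{-cR\|\gamma'\|\cosh s}$. For nearby generic angles $\vt'<\vt''$ we have
\begin{equation}\label{sumjumps}
Y_\gamma^{(u,\vt'')}-Y_\gamma^{(u,\vt')}=\sum_{\vt'<\arg\ell_{\gamma'}<\vt''}j_{\gamma'}.
\end{equation}
For finite compositions this is a telescoping sum, and the general case follows by dominated convergence.

Let $\Upsilon_\gamma$ be the expression in \eqref{GMN} formed with our $\cX$. By rotating each contour away from $\zeta$, we see that its terms are bounded uniformly in $\zeta$, with summable bounds. The term with charge $\gamma'$ jumps by $j_{\gamma'}$ across $\ell_{\gamma'}$. After subtracting $j_{\gamma'}$ on the counterclockwise side, it is holomorphic across this ray. Summing over $\gamma'$ and using \eqref{sumjumps}, we find that
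\[
\log(\cX_\gamma/\cX_\gamma^{\rm sf}(p))-\Upsilon_\gamma
\]
extends holomorphically to $\C^\times$. It is bounded by Step 2 and \eqref{I2}, so it is constant.

The equivariance in Proposition \ref{RH} gives $\overline{\cX_\gamma(\zeta)}=\cX_{-\gamma}(-1/\bar\zeta)$. The constant is therefore imaginary, and we call it $i\Delta\theta_\gamma(p)$. It is additive in $\gamma$ and zero on $\Gamma_f$. Thus $\cX(p,\cdot)$ solves \eqref{GMN} at the point $\Phi(p)=(u,\theta+\Delta\theta(p))$.

\emph{Step 4: the map $\Phi$.} Let $\zeta\to0$ along a generic ray. Then $\Upsilon$ and $\Upsilon^0$ have limits. These are real, as one sees by pairing $\gamma'$ with $-\gamma'$. The displacement of $T_n^\ve(\xi)$ tends to $0$. Hence
\begin{equation}
\Delta\theta(p)=\im\lim_{\zeta\to0}\Big(Y^\ve(P_n(p,\zeta),\zeta)-Y^\ve(p,\zeta)\Big).
\end{equation}
By \eqref{close}, the functions under the limit are holomorphic and uniformly bounded on a complex ball of radius $ce^{-2\kappa R}$. They converge at a dense set of real points. By Vitali's theorem they converge on the whole ball.

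So $\Delta\theta$ extends real analytically to $N^\kappa$, with $\|\Delta\theta\|\le e^{-7\kappa R}$. Its derivatives with respect to the angles are $O(e^{-4\kappa R})$. On each torus fiber, $\Phi$ is then a local diffeomorphism homotopic to the identity, and hence a diffeomorphism.

By the Cauchy estimates for $f$, the values of $\log\cX^0$ at $p$ and at $\Phi(p)$ differ by at most $e^{-3\kappa R}$. Since $\nu\ge e^{-\kappa R}$, the solution is small. Finally, by \eqref{transport} the map \eqref{branch} equals $Y^\xi\circ\Phi^{-1}$. This map is smooth and pulls $\sigma$ back to $\Phi_*\varpi(\zeta)$.
\end{proof}

\begin{prop}\label{unique}
For $\kappa$ small and $R$ large, small solutions over generic points of $B^\kappa$ are unique.
\end{prop}

\begin{proof}
Let $\Delta_\gamma$ be the difference of the $\Upsilon_\gamma$ of two small solutions. Let $\mathsf n_\gamma$ be the supremum of $\|\Delta_\gamma/\cosh s\|_{L^2(\dd s)}/\|\gamma\|$ over the rays on which $\Delta_\gamma$ is defined. Then $\mathsf n=\sup_{\gamma\ne0}\mathsf n_\gamma$ is finite.

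Between two rays at an angle $\varphi$, the kernel of \eqref{GMN} is $\coth\frac12(t-s-i\varphi)$. It is the sum of $\sgn(t-s)$, a truncated Cauchy kernel, and a kernel bounded by $Ce^{-|t-s|}$. The last two act boundedly on $L^2(\R)$, uniformly in $\varphi$. The integral operator $\mathcal I$ therefore satisfies
\[
\|\mathcal If/\cosh\|_{L^2}\le C\big(\|f\|_{L^1}+\|f\|_{L^2}\big)\le C\|f\cosh\|_{L^2}.
\]

On $\ell_{\gamma'}$, the difference of the two integrands is $\mu_{\gamma'}\Delta_{\gamma'}$. Here $|\mu_{\gamma'}|$ is at most the supremum of $|X_{\gamma'}/(1-X_{\gamma'})|$ over the segment joining the two logarithms. Smallness and \eqref{I2} give $|\mu_{\gamma'}|\le e^{-cR\|\gamma'\|\cosh t}$ for heavy $\gamma'$. For $\gamma'=\pm\gamma_j$ they give
\[
|\mu_{\gamma'}|\le\big(e^{\pi R|z_j|\cosh t}-1\big)^{-1}\le C\nu^{-2}/\cosh^2t.
\]
The light charges do not contribute to $\Upsilon_{\pm\gamma_j}$. Summing with (N2), we obtain
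\[
\mathsf n_{\pm\gamma_j}\le Ce^{-cR}\mathsf n,\qquad\mathsf n\le Ce^{-cR}\mathsf n+C\nu^{-2}\max_{j,\pm}\mathsf n_{\pm\gamma_j}\le Ce^{(2\kappa-c)R}\mathsf n.
\]
So $\mathsf n=0$, and then \eqref{GMN} shows that the two solutions agree everywhere.
\end{proof}

\begin{thm}\label{main}
Let $(B',\Gamma,Z,\Omega)$ be nodal at $u_0$, of type $(d_1,\dots,d_k)$. There are $\delta,\kappa,c,R_0>0$ such that the following holds for all $R\ge R_0$ and all $\theta_f$.
\begin{itemize}
\item[(i)] Over $B_\delta$, the completed space $\cM$ carries a real analytic, positive definite HK structure $(\omega_1^0,\omega_2^0,\omega_3^0+\eta)$, with $|\nabla^l\eta|\le C_le^{-cR}$ everywhere for all $l\ge0$.
\item[(ii)] Over $B^\kappa$, the GMN equations have a unique small solution at each point over a generic $u$, and the GMN structure exists. A fiber-preserving diffeomorphism, exponentially close to the identity, identifies it with the structure in (i).
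\end{itemize}
The space $\cM$ is a manifold if all $d_j=1$, and an orbifold in general. For $k=1$ it has $d_1$ singular loci over $D$, of transverse type $A_{d_1-1}$.
\end{thm}

\begin{proof}
Combine Propositions \ref{HK}, \ref{exist} and \ref{unique}, and pass to the quotient by $G$.
\end{proof}

\begin{cor}\label{global}
Let $B$ be a Riemann surface, let $D\subset B$ be discrete, and let $(B\setminus D,\Gamma,Z,\Omega)$ be nodal at every point of $B$, with $k=0$ off $D$. Let $B_0\subset B$ be open and relatively compact. For large $R$, the GMN structure exists over $B_0$ outside exponentially small discs around $D$. It extends to a positive definite HK orbifold over all of $B_0$, which is a manifold if the light charges are primitive.
\end{cor}

\begin{proof}
Cover $\overline B_0$ by finitely many discs as in Theorem \ref{main}. Choose them so that each point of $D\cap\overline B_0$ is the center of one disc and lies outside the closures of the others. On an overlap, both solutions are exponentially close to $\cX^{\rm sf}$. They are therefore small for either model, and they agree by uniqueness. The local spaces are then glued by the maps $\Phi$.
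\end{proof}

This applies, for example, to the pentagon data of \cite[Section 8]{Ne}.

\section{The resolved conifold}\label{seccon}

In this section $t$ and $\delta$ have the meaning they have in \cite{AST}. The lattice has a frame $(\beta^\vee,\beta,\delta)$, where $\delta$ is a flavor charge, and
\begin{equation}
Z_\beta=t,\qquad Z_\delta=1,\qquad\tau=\frac{\dd Z_{\beta^\vee}}{\dd t}=\frac1{2\pi i}\log(1-e^{2\pi it})-t.
\end{equation}
The non-zero indices are $\Omega(\pm\beta+n\delta)=1$ for $n\in\Z$, and $\Omega(n\delta)=-2$ for $n\ne0$. These data are nodal at $t=0$ with $k=d_1=1$, so Theorem \ref{main} applies. Since the spectrum is mutually local, we can also treat all $R>0$.

We take $\theta_f=0$ and write $\theta=\theta_\beta$. We keep working with twisted characters, which agree locally with the untwisted ones of \cite{AST}. By \cite[Section 3.2]{AST}, with $Z$ replaced by $RZ$, the K\"ahler forms have the shape \eqref{OV} with potential
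\begin{equation}\label{Vcon}
V^{\rm con}(t,\theta)=\im\tau+\frac1\pi\sum_{n\in\Z}\sum_{m>0}\cos(m\theta)K_0(2\pi Rm|t-n|).
\end{equation}
As observed in \cite[Section 3.3]{AST}, they differ from Ooguri-Vafa forms by forms in $t,\theta$ that are smooth near $t=0$. Indeed, the differences come from the terms with $n\neq0$ and from the holomorphic function $\tau-\frac1{2\pi i}\log t$. So for every $R$ the K\"ahler forms extend smoothly over the nodal fiber of $N^{\rm ov}$.

\begin{thm}\label{conifold}
Let $\gamma_E$ be the Euler-Mascheroni constant. The equation
\begin{equation}\label{Rc}
\log\frac{e^{\gamma_E}R}\pi+4\sum_{n,m>0}(-1)^mK_0(2\pi Rmn)=0
\end{equation}
has a unique solution $R_c>0$, and $1.76<\pi e^{-\gamma_E}<R_c<1.77$.
\begin{itemize}
\item If $R>R_c$, the extended forms define a smooth positive definite HK structure on a neighborhood of the whole nodal fiber.
\item If $R=R_c$, their degeneracy locus in this fiber is the circle $\theta=\pi$.
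\item If $R<R_c$, it consists of exactly two circles. The metric is negative definite on the band between them that contains $\theta=\pi$.
\end{itemize}
\end{thm}

\begin{proof}
Let $\omega_\alpha^*$ be the K\"ahler forms of the metric $g_*$ from Section \ref{secmodel}. By \eqref{OV},
\[
\omega_\alpha\wedge\omega_{\alpha'}=(V^{\rm con}/V_*)\,\omega^*_\alpha\wedge\omega^*_{\alpha'}.
\]
Since $V^{\rm con}-V_*$ is smooth, the ratio equals $1$ at the node. At the other points of the fiber, the forms degenerate exactly where $V^{\rm con}=0$, and the sign of the metric is that of $V^{\rm con}$. It remains to study $V^{\rm con}(0,\theta)$ for $0<\theta<2\pi$.

Poisson resummation \cite[8.526.1]{GR} gives
\begin{multline*}
\sum_{m>0}\cos(m\theta)K_0(mx)=\frac12\Big(\gamma_E+\log\frac x{4\pi}\Big)+\frac{\pi}{2\sqrt{x^2+\theta^2}}\\
+\frac\pi2\sum_{l\ne0}\Big(\frac1{\sqrt{x^2+(\theta+2\pi l)^2}}-\frac1{2\pi|l|}\Big).
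\end{multline*}
We apply this to the term $n=0$ of \eqref{Vcon}, and use $\im\tau=-\frac1{2\pi}\log(2\pi|t|)+O(|t|)$. With $\psi$ the digamma function, we find
\begin{equation}\label{V0}
2\pi V^{\rm con}(0,\theta)=\log\frac R{4\pi}-\frac12\psi\Big(\frac\theta{2\pi}\Big)-\frac12\psi\Big(1-\frac\theta{2\pi}\Big)+4\sum_{n,m>0}\cos(m\theta)K_0(2\pi Rmn).
\end{equation}
This is symmetric about $\theta=\pi$, and it tends to $+\infty$ as $\theta\to0$. Since $\psi$ is strictly concave, the digamma terms together are strictly decreasing on $(0,\pi]$. For the last term we use
\begin{equation}\label{heat}
4\sum_{m>0}\cos(m\theta)K_0(mx)=\int_0^\infty\Big(\sum_{m\in\Z}e^{im\theta-m^2y}-1\Big)e^{-x^2/4y}\frac{\dd y}y,
\end{equation}
together with the Jacobi triple product
\[
\sum_{m\in\Z}e^{im\theta-m^2y}=\prod_{l>0}(1-e^{-2ly})\big(1+2e^{-(2l-1)y}\cos\theta+e^{-(4l-2)y}\big).
\]
The product is decreasing in $\theta\in[0,\pi]$, and it is less than $1$ at $\theta=\pi$. So $V^{\rm con}(0,\theta)$ is strictly decreasing on $(0,\pi]$. Since $\psi(\frac12)=-\gamma_E-2\log2$, the minimum of \eqref{V0} is the left-hand side of \eqref{Rc}.

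At $\theta=\pi$, the expression \eqref{heat} is negative and increasing in $x$. The left-hand side of \eqref{Rc} is therefore strictly increasing in $R$, and it is negative at $R=\pi e^{-\gamma_E}=1.7638\ldots$\,. At $R=1.77$ the logarithm exceeds $3\cdot10^{-3}$. The sum over $m$ is alternating, and $K_0(x)\le e^{-x}$ for $x\ge2$. So the second term has absolute value at most $4\sum_{n>0}e^{-11n}<10^{-4}$. This locates $R_c$, and the three cases follow.
\end{proof}

\section{Some closing remarks}

Theorem \ref{main} does not assert that the equations \eqref{GMN} can be solved literally where some $|Z_{\gamma_j}|\le e^{-\kappa R}$. Once $R|Z_{\gamma_j}|$ is smaller than the heavy corrections, nothing guarantees that $|\cX_{\gamma_j}|<1$ on $\ell_{\gamma_j}$, and the logarithm in \eqref{GMN} needs an interpretation. Proposition \ref{RH} takes over in that region. The resulting metric is real analytic, so it is the analytic continuation of the GMN metric. The region $B^\kappa$ is much larger than the region $R|Z_{\gamma_j}|\gg1$, for which the iteration of \cite{GMN,Ne} was designed.\\

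The support property and the exponential bound in (N2) are hypotheses, and they have to be checked in each example with an infinite spectrum. We have not addressed completeness at infinity in the base, or points where mutually non-local charges become light together. The models of \cite{FZ} also allow non-unimodular lattices and more general mutually local light sectors than (N1). Our proof uses the model mainly through Propositions \ref{model} and \ref{theta} and Lemma \ref{conj}, and it would be interesting to establish these in that generality.

\end{document}
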